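\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{setspace}
\usepackage{natbib}
\bibpunct{(}{)}{;}{a}{,}{,}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{The Limits of Truthful Ascending Package Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ascending package auctions such as the Combinatorial Multi-Round Ascending Auction are efficient under truthful bidding, but truthful bidding need not be an equilibrium. We determine how much efficiency must be given up to make it one. With $n$ bidders, $m$ goods, and arbitrary valuations, the best welfare guarantee of a pay-as-bid ascending auction with a truthful ex-post equilibrium is a fraction $\min\{n,\sqrt m\}^{-1+o(1)}$ of the optimum. The bound allows non-linear personalized prices, any closing rule, lotteries over such auctions, and any number of rounds. An English auction for a single lot, or a lottery between it and posted linear prices, already attains it. The bound persists if winners are forgiven a fraction $\alpha$ of their bids and truthful bidders forgo a fraction $\beta$ of their best payoff, provided that $\alpha+\beta<1$. If $\alpha+\beta\ge1$, full efficiency is attainable.
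\end{abstract}

\onehalfspacing

\section{Introduction}

Spectrum licenses are often complements, and much work in auction design has sought a counterpart of the English auction for such goods. The English auction combines three properties. Prices rise and the winner pays what she bid. Truthful bidding is an equilibrium whatever bidders believe about each other. The outcome is efficient. When goods are substitutes, package auctions can keep all three \citep{AM02,dVSV07}. For general valuations they can keep the first and the third \citep{PU00,AM02}, or the second and the third \citep{MP07}.

The Combinatorial Multi-Round Ascending Auction (CMRA), used for spectrum in Denmark and Norway, is a recent pay-as-bid design. \citet{KT22} prove that it is efficient under truthful bidding for arbitrary valuations. They also show that truthful bidding is an ex-post equilibrium for a single divisible good with non-decreasing marginal values and equal caps, and that any asymmetry in the caps destroys this equilibrium. They leave heterogeneous goods and other activity rules for future work.

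Their findings raise a question that is not specific to the CMRA. \emph{How efficient can a pay-as-bid ascending auction be if truthful bidding must be an ex-post equilibrium?} Exact efficiency is known to be out of reach \citep{BO02,dVSV07}. But a designer is free to use reserve prices, to exclude bidders, to leave goods unsold, and to close at allocations that do not maximize revenue. When each bidder wants one known package, these instruments limit the loss to a logarithmic factor \citep{CGS22,A26}. One might hope for a similar result when bidders choose among packages.

We show that the loss is instead nearly as large as it could be. With $n$ bidders and $m$ goods, the best guarantee is a fraction
\[
\min\{n,\sqrt m\}^{-1+o(1)}
\]
of the efficient welfare (Theorem~\ref{thm:main}). The fraction $1/n$ is obtained by selling everything as one lot, and about $1/\sqrt m$ by randomizing between that and posted linear prices. In the worst case, then, package prices add almost nothing once truthful bidding has to be an equilibrium. If caps restrict each bidder to one of $c$ lots of every good, the same statement holds with $m^{1/(c+1)}$ in place of $\sqrt m$. The auctioneer may use unlimited computation and communication, and may know the distribution from which the valuations are independently drawn.

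The cause is the order in which an ascending auction learns. A truthful bidder discloses a less valuable package only after she has bid up her more valuable ones. If one of those later turns out to have been cheaply available, she regrets her bids. The auctioneer must therefore rule out this possibility before he knows what the other bidders want. We construct economies in which doing so leaves him too few ways to divide the goods.

Our second result identifies exactly how far the requirements must be relaxed (Theorem~\ref{thm:threshold}). Suppose that winners can be forgiven a fraction $\alpha$ of their bids, and that truthful bidding need only earn a fraction $1-\beta$ of the payoff from any misreport. If $\alpha+\beta<1$, the best guarantee has the same order as before. If $\alpha+\beta\ge1$, there is a fully efficient auction. For example, neither a 99\% discount nor a tolerance for hundredfold gains from manipulation is enough by itself.

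The closest earlier results concern exact implementation of the Vickrey--Clarke--Groves (VCG) outcome. \citet{GS00} show that one path of linear prices cannot implement it even for substitutes. \citet{BO02} characterize when package prices can support VCG payments, and \citet{dVSV07} show that ascending auctions can fail to reach them once a single bidder's valuation violates the substitutes condition. \citet{MP07} and \citet{Bar18} recover the VCG outcome by separating payments from final prices. None of these papers quantifies the welfare cost of charging bids. \citet{BN10} obtain large losses, but for auctions whose prices are linear or anonymous, and \citet{NS06} do so for protocols with limited communication. Those bounds do not involve incentives, and they do not apply to our class, which contains auctions that are efficient under truthful bidding.

For bidders with one-dimensional types, the relevant auctions are the clock auctions of \citet{MS20}. Following \citet{DGR17} and \citet{CGS22}, \citet{A26} show that their optimal loss factor is $\Theta(\log n)$, or $\Theta(\log n/\log\log n)$ with randomization. To our knowledge, these were also the strongest bounds available for our question. \citet{Ron24} proves a linear bound for deterministic obviously strategy-proof mechanisms. That requirement is much stronger than ex-post equilibrium: her bound holds for additive valuations, for which the auctions studied here can be efficient.

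We borrow two tools. Our economies consist of mutually incompatible ways of dividing the goods, as in lower bounds for online selection that go back to \citet{BIK07}. We fit them into few goods using a theorem of \citet{FPT26}. The matching posted-price auction adapts \citet{DNS12} and \citet{KV12}. What is new is the impossibility argument. It cannot be taken from the online setting, because an ascending auction may postpone every allocation decision until it has heard from everyone.

Section~\ref{sec:example} gives an example and Section~\ref{sec:model} sets out the model. Section~\ref{sec:main} contains the main theorem, and Section~\ref{sec:discounts} treats discounts and approximate incentives. Section~\ref{sec:cmra} returns to the CMRA, and Section~\ref{sec:conclusion} concludes. Proofs are in Appendix~\ref{app:proofs}.

\section{Illustrative Example: Bidding Against Oneself}\label{sec:example}

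There are five bidders and 25 goods, which we identify with the points of the plane $\mathbb Z_5^2$. The lines of this plane form six parallel classes, which we call \emph{plans}. Each plan assigns one of its five lines to each bidder. Lines from different plans intersect, so two bidders can both be served only under the same plan.

Bidder $i$'s \emph{favorite} is her line in plan $i$. She also has a privately known \emph{fallback}, which is her line in one other plan. A package is worth \$3 to her if it contains her favorite, \$1 if it contains only her fallback, and nothing otherwise. If all five fallbacks belong to plan 6, that plan is efficient and yields \$5.

Consider an efficient pay-as-bid ascending auction. As long as a bidder can earn more than \$1 at the current prices, she has no reason to bid for her fallback, even at a price of zero. The auction therefore runs in the same way for all fallbacks until some bidder's surplus drops to \$1 or less. Efficiency requires that this happens. Suppose that bidder 1 is among the first to whom it does. She has now offered at least \$2 for her favorite, and her final payoff is at most \$1.

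It may be, however, that the other four fallbacks all belong to plan 1. Suppose that bidder 1 had behaved from the start as if she wanted only her line in plan 1 and valued it at \$1. Plan 1 would have been efficient, and she would have won her favorite for at most \$1. Her payoff would have been at least \$2. Truthful bidding is thus not an ex-post equilibrium.

Here the designer has an obvious response. He can withdraw plans 1 to 5, which contain the favorites, and offer plan 6 alone. This works because he knows where the favorites are. In the economies of Section~\ref{sec:main} there are many plans, and each bidder's favorites are scattered among them at random. The list of plans that she can obtain cheaply cannot depend on her own report, so it can avoid her favorites only by being short. A short list is unlikely to contain a plan that suits many bidders.

\section{Ascending Package Auctions}\label{sec:model}

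There are $n$ bidders and a set $M$ of $m$ goods. Each good comes in $c\ge1$ identical lots, and each bidder is capped at one lot of each good. The standard combinatorial auction has $c=1$. A \emph{package} is a set $x\subseteq M$. An allocation $(x_1,\dots,x_n)$ is feasible if every good belongs to at most $c$ of its packages.

Bidder $i$ has a monotone valuation $U_i\colon 2^M\to\mathbb Z_+$ with $U_i(\varnothing)=0$. Her payoff from winning $x_i$ and paying $t_i$ is $U_i(x_i)-t_i$.\footnote{Integer values let us describe auctions in discrete rounds. The impossibility results apply to any larger domain.} Welfare is $W=\sum_iU_i(x_i)$, and $W^\star$ is its maximum over feasible allocations. Logarithms are natural unless a base is shown.

\paragraph{Prices.} In each round the auctioneer quotes to each bidder $i$ a price function $p_i\colon2^M\to[0,\infty]$ with $p_i(\varnothing)=0$. Prices may be non-linear and personalized, but no price ever falls. The bidder's \emph{surplus} in the round is
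\[
V_i=\max_{x\subseteq M}\,\bigl(U_i(x)-p_i(x)\bigr).
\]
It is non-negative and weakly decreases over time.

\paragraph{Truthful bidding.} A truthful bidder bids
\[
B_i(x)=U_i(x)-V_i\qquad\text{on every package $x$ with }U_i(x)\ge V_i .
\]
This is the CMRA-truthful strategy of \citet{KT22}. The bid equals the quoted price exactly on the demanded packages. We let the auctioneer observe $V_i$ as well as these bids. Since he may ignore what he observes, the model includes auctions that ask only for demanded packages, in which truthful bidding is usually called straightforward bidding.

\paragraph{Price adjustment and closing.} The next prices, the decision to close, the allocation, and the payments are arbitrary functions of everything observed so far. At each valuation profile the auction closes after finitely many rounds with a feasible allocation.\footnote{Rounds enter the impossibility proof only through Lemma~\ref{lem:simulation}. For a continuous clock, one runs the same simulation from one opening to the next.} Each bidder either wins nothing and pays nothing, or wins a package $x_i$ with $U_i(x_i)\ge V_i$ in the final round.

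\paragraph{Payments.} The auction is \emph{pay-as-bid} if each winner pays her final bid $B_i(x_i)$. This includes every auction that awards demanded packages at final prices. More generally, for $\alpha\in[0,1]$, the auction has \emph{discount at most $\alpha$} if each winner's payment satisfies
\begin{equation}\label{eq:discount}
(1-\alpha)B_i(x_i)\le t_i\le U_i(x_i).
\end{equation}

\paragraph{Incentives.} Write $x_i(U)$ and $t_i(U)$ for the outcome of truthful bidding at profile $U$. For $\beta\in[0,1]$, the auction has \emph{regret at most $\beta$} if, for all $U$, $i$, and $U_i'$,
\begin{equation}\label{eq:regret}
U_i(x_i(U))-t_i(U)\ \ge\ (1-\beta)\bigl[U_i(x_i(U_i',U_{-i}))-t_i(U_i',U_{-i})\bigr].
\end{equation}
If truthful bidding is an ex-post equilibrium, then \eqref{eq:regret} holds with $\beta=0$. This is so under any information policy and any activity rule that permits truthful bidding, because a bidder can always imitate another valuation. We call an ascending auction that satisfies \eqref{eq:discount} and \eqref{eq:regret} an \emph{$(\alpha,\beta)$-auction}.

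\paragraph{Guarantees.} The designer may choose an auction at random, provided that each auction in his lottery meets the requirements. The \emph{guarantee} of the lottery is the largest $\rho$ such that $\E[W]\ge\rho W^\star$ at every valuation profile.

\section{Outcomes under truthful equilibrium bidding}\label{sec:main}

\subsection{Efficiency}

Throughout, $c$ is fixed and
\[
\kappa=\min\{n,\ m^{1/(c+1)}\}\ge2 .
\]

\begin{theorem}\label{thm:main}
Consider pay-as-bid ascending auctions in which truthful bidding is an ex-post equilibrium. There is a constant $D$, depending only on $c$, for which the following hold.
\begin{enumerate}[label=(\roman*)]
\item There is a distribution of valuations, independent across bidders, under which $\E[W^\star]>0$ and every such auction satisfies
\[
\E[W]\le\frac{e^{D\sqrt{\log\kappa}}}{\kappa}\,\E[W^\star].
\]
Hence no lottery over such auctions has a guarantee above $e^{D\sqrt{\log\kappa}}/\kappa$.
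\item Some lottery over such auctions has a guarantee of at least $1/(D\kappa\log\kappa)$.
\end{enumerate}
In particular, the best guarantee is $\kappa^{-1+o(1)}$ as $\kappa\to\infty$.
\end{theorem}

When $m\ge n^{c+1}$, the theorem also settles the deterministic case. The English auction for the package $M$ guarantees $1/n$, and nothing improves on it by more than a factor $n^{o(1)}$.

\subsection{Economies with many plans}

We first enlarge the family of plans in the example.

\begin{lemma}\label{lem:plans}
There is a constant $D_0$ such that, for every sufficiently large $s$, there are at most $s^{c+1}e^{D_0\sqrt{\log s}}$ goods, a set $A$ of $s^{2s}$ plans, and non-empty packages $S_i(a)$ for $i\in\{1,\dots,s\}$ and $a\in A$, with two properties.
\begin{enumerate}[label=(\roman*)]
\item For each plan $a$, the allocation $(S_1(a),\dots,S_s(a))$ is feasible.
\item If $c+1$ distinct bidders $i$ are assigned plans $a_i$ that are not all the same, then their packages $S_i(a_i)$ have a good in common.
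\end{enumerate}
\end{lemma}

Next we describe the valuations of these $s$ bidders. Fix integers $H\ge3$, $C\ge6$, and $h$ such that
\begin{equation}\label{eq:parameters}
1\le h\le s-2\qquad\text{and}\qquad C^{h+1}\ge s .
\end{equation}
A \emph{type} $\theta_i$ assigns to each plan a \emph{level} $\theta_i(a)\in\{-1,0,\dots,h\}$. The associated valuation is
\[
U_i(x)=\max\bigl\{H^{\theta_i(a)}:\ \theta_i(a)\ge0,\ S_i(a)\subseteq x\bigr\},
\]
where the maximum of the empty set is zero. Levels are drawn independently across bidders and plans, with
\begin{equation}\label{eq:prior}
\Pr[\theta_i(a)=\ell]=q_\ell:=s^{-2C^\ell}\qquad\text{for }\ell=0,\dots,h,
\end{equation}
and level $-1$ otherwise. Moving up one level multiplies the value by $H$ and raises the probability to the power $C$. The plans at level $\ell+1$ play the role of favorites for the plans at level $\ell$.

\begin{proposition}\label{prop:hard}
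Let $\delta=1-\alpha-\beta>0$ and $H>1+\delta^{-2}$. Under the distribution \eqref{eq:prior}, $\E[W^\star]\ge s/2$, whereas every $(\alpha,\beta)$-auction satisfies
\[
\E[W]\le(5C+c+1)H^h .
\]
\end{proposition}

Part (i) of Theorem~\ref{thm:main} follows by taking $H=3$ and choosing both $h$ and $\log C$ close to $\sqrt{\log s}$.

\begin{remark}
Three possible values already force a polynomial loss. With $\alpha=\beta=0$, $H=3$, $h=1$, and $C=\lceil\sqrt s\,\rceil$, every package is worth $0$, $1$, or $3$, and expected welfare is $O(\sqrt s)$.
\end{remark}

\subsection{Why few bidders can be served}

There are enough plans that, with constant probability, one of them is valuable to all $s$ bidders. To see why the auction cannot use it, take $\alpha=\beta=0$ and consider the moment at which bidder $j$ is about to disclose her plans at level $\ell$. Her surplus has fallen to $H^\ell$ or below. Put a plan on her \emph{list} if she could obtain it for at most $H^\ell$, by some report, against some opponents who are consistent with what they have disclosed so far.

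The list contains no plan to which she gives level $\ell+1$. Such a plan would offer her a payoff of at least $H^{\ell+1}-H^\ell>H^\ell$ against those opponents. Yet her own type can affect the list only by changing how many levels each opponent has disclosed, and there are at most $(h+2)^{s-1}$ possibilities for that. With high probability, none of these lists can miss her plans at level $\ell+1$ unless it has fewer than $s^2/q_{\ell+1}=s^2q_\ell^{-C}$ entries.

Now let $j$ be the first to disclose level $\ell$ among the bidders who eventually win at that level. The winning plan is on her list, and the list was fixed before any of these bidders disclosed level $\ell$. Each of them gives a given plan level $\ell$ with probability about $q_\ell$. A list of length $s^2q_\ell^{-C}$ can accommodate only $O(C)$ such coincidences. Thus each level below the top has $O(C)$ winners, and the top level is too rare to have more.

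\subsection{A simple auction that matches the bound}

The positive part of Theorem~\ref{thm:main} needs neither additional bids nor non-linear prices for the winners of individual goods.

\begin{proposition}\label{prop:posted}
There is a lottery over pay-as-bid ascending auctions, each with truthful bidding as an ex-post equilibrium, whose guarantee is at least
\[
\frac{1}{32(c+1)\,L\,m^{1/(c+1)}},\qquad\text{where }L=\lfloor\log_2(64cm)\rfloor+1 .
\]
The auctions use only reports of demanded packages.
\end{proposition}

With probability one half the designer runs an English auction for $M$. Otherwise he uses a random sample of bidders to set an opening price, as in \citet{DNS12}. He then approaches the remaining bidders one at a time with rising linear prices, as in \citet{KV12}. We include the analysis to verify that these ideas fit the ascending format.

\section{Discounts and approximate incentives}\label{sec:discounts}

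Theorem~\ref{thm:main} asks that winners pay their bids in full and that truthful bidding be exactly optimal. A designer might relax either requirement. The next theorem shows that the two relaxations trade off one for one, and that the exponent does not change until they reach a sharp threshold.

\begin{theorem}\label{thm:threshold}
Fix $c\ge1$ and $\alpha,\beta\in[0,1]$.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha+\beta<1$, the best guarantee of a lottery over $(\alpha,\beta)$-auctions is $\kappa^{-1+o(1)}$. Both parts of Theorem~\ref{thm:main} hold for these auctions, with $D$ depending only on $c$ and $\alpha+\beta$.
\item If $\alpha+\beta\ge1$, there is a deterministic $(\alpha,\beta)$-auction that is efficient at every valuation profile.
\end{enumerate}
\end{theorem}

The threshold has a simple explanation. A bidder who has bid nearly her whole value for a favorite keeps at most about a fraction $\alpha$ of that value. If she could have had the favorite almost for free, she must keep about a fraction $1-\beta$. When $\alpha<1-\beta$, a large enough gap between levels makes these demands incompatible, and the argument of Section~\ref{sec:main} applies. When $\alpha\ge1-\beta$, the auctioneer can elicit all values and charge each winner the larger of her VCG payment and her discounted bid.

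The endpoints of the threshold are familiar. The auctions of \citet{MP07} have $(\alpha,\beta)=(1,0)$, and the CMRA has $(\alpha,\beta)=(0,1)$. In each case the $1$ cannot be replaced by a smaller constant.

\section{What the theory implies for the CMRA}\label{sec:cmra}

Under CMRA-truthful bidding, the CMRA is a pay-as-bid ascending auction with linear clock prices. Theorem~\ref{thm:main} therefore covers every redesign of its price adjustment rule, closing rule, activity rule, and information policy. It also covers reserve prices and personalized clocks. Any such redesign that makes CMRA-truthful bidding an ex-post equilibrium for all valuations has a guarantee of at most $\kappa^{-1+o(1)}$.

The caps in our model are symmetric. Hence the truthful and efficient equilibrium that \citet{KT22} find for one good under symmetric caps does not extend to general complementarities among heterogeneous goods, even approximately. Caps that leave room for more bidders do help. Allowing each bidder a share $1/c$ of every good changes the dependence on $m$ to $m^{-1/(c+1)}$, but posted prices benefit equally.

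Three limits of the results should be kept in mind. First, they are worst-case statements, and the bidders in our construction value exponentially many packages. Second, they concern truthful bidding and do not rule out good equilibria in other strategies. Third, a format that lets a bidder win with an old bid, which she has not raised as her surplus fell, grants a discount in our terminology. That discount can be as large as $\alpha=1$.

\section{Conclusion}\label{sec:conclusion}

For substitutes, an ascending auction can charge bids, make truthful bidding an ex-post equilibrium, and allocate efficiently. For general valuations, we have shown that the first two properties leave essentially no better guarantee than a single lot or posted prices. An efficient design must restrict the valuations it is meant for, or accept large discounts or large gains from strategic bidding.

Several questions remain open. Our proof applies the incentive constraint at profiles that are very unlikely, and to every realization of the designer's lottery. It does not settle whether Bayes--Nash equilibrium, or truthfulness in expectation over the lottery, permits a much better guarantee. We also do not know the best deterministic guarantee when bidders are numerous relative to goods, or the best guarantee when each bidder wants only a few packages.

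\appendix

\section{Omitted Proofs}\label{app:proofs}

\subsection{Proofs of Section~\ref{sec:main}}

Two partitions of a set are \emph{qualitatively independent} if every block of one meets every block of the other. We use the following result of \citet[Theorem 4]{FPT26}. \emph{There is a constant $D_0>0$ such that, for every sufficiently large integer $s$, some set $\Omega$ of at most $s^2e^{D_0\sqrt{\log s}}$ points has $s^{3s}$ pairwise qualitatively independent partitions into $s$ blocks.}

\begin{proof}[Proof of Lemma~\ref{lem:plans}]
Let $A$ index $s^{2s}$ of these partitions, and let $\Omega_1(a),\dots,\Omega_s(a)$ be the blocks of partition $a$. The goods are the pairs $(\omega,T)$, where $\omega\in\Omega$ and $T$ is a set of $c-1$ of the $s$ bidders. There are at most $|\Omega|s^{c-1}$ goods. Define
\[
S_i(a)=\{(\omega,T):\ \omega\in\Omega_i(a)\ \text{ or }\ i\in T\}.
\]
Under a single plan, $(\omega,T)$ is used by the members of $T$ and by at most one other bidder. This proves (i). For (ii), choose bidders $i\ne j$ among the $c+1$ with $a_i\ne a_j$, and choose $\omega\in\Omega_i(a_i)\cap\Omega_j(a_j)$. Let $T$ consist of the other $c-1$ bidders. Then $(\omega,T)$ lies in all $c+1$ packages.
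\end{proof}

We prepare the proof of Proposition~\ref{prop:hard} with two lemmas. Fix an $(\alpha,\beta)$-auction, and let $\delta$ and $H$ be as in the proposition. Then
\begin{equation}\label{eq:H}
\delta(H-1)>1/\delta\ge1 .
\end{equation}
For $d\in\{0,\dots,h+1\}$, let $\theta_i^{[d]}$ denote the function $a\mapsto\max\{\theta_i(a),d-1\}$. It records which plans have level at least $d$, and their levels. It therefore determines which packages are worth at least $H^d$, and their values. The function $\theta_i^{[h+1]}$ carries no information, and $\theta_i^{[0]}=\theta_i$.

We simulate the auction by a procedure that keeps a \emph{depth} $d_i$ for each bidder and knows only $\theta_i^{[d_i]}$. All depths start at $h+1$. To \emph{open} $(i,\ell)$ is to lower $d_i$ from $\ell+1$ to $\ell$.

\begin{lemma}\label{lem:simulation}
There is a deterministic procedure that makes one opening at a time, computes the outcome of the auction, and has the following properties.
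\begin{enumerate}[label=(\roman*)]
\item It opens $(i,\ell)$ at some stage if and only if bidder $i$'s final surplus is at most $H^\ell$.
\item Suppose that it reaches depths $(d_i)$ on the profile $\theta$. On every profile $\eta$ with $\eta_i^{[d_i]}=\theta_i^{[d_i]}$ for all $i$, it makes the same openings up to that stage and takes the same next step.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the observations of all earlier rounds have been computed, so that the current prices are known. Take the bidders in a fixed order. For bidder $i$, open $(i,d_i-1)$ repeatedly for as long as $d_i\ge1$ and $V_i\le H^{d_i-1}$.

This test can be carried out using $\theta_i^{[d_i]}$. A package worth less than $H^{d_i}$ is worth at most $H^{d_i-1}$, and prices are non-negative. So $V_i>H^{d_i-1}$ holds exactly when some package worth at least $H^{d_i}$ yields a payoff above $H^{d_i-1}$.

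When the repetition ends, either $d_i=0$ and the type is known, or $V_i>H^{d_i-1}$. In the second case every package with $U_i(x)\ge V_i$, and in particular every demanded package, is worth at least $H^{d_i}$. In both cases $V_i$ and all the bids can be computed. Hence the simulation can proceed to the next round or to the outcome.

Property (i) holds because surplus never rises. Property (ii) follows by induction on the steps, since each step depends only on the data known at the time, and those data are determined by the data known later.
\end{proof}

For a bidder $j$ and a profile $\eta_{-j}$ of the other bidders' types, the \emph{menu} at $\eta_{-j}$ is the set of all pairs $(x,t)$ of a package and a payment that $j$ obtains by bidding truthfully according to some type.

Fix a profile $\theta$, a bidder $j$, a level $\ell\in\{0,\dots,h-1\}$, and a vector of depths $d=(d_i)_{i\ne j}$. Let $U_j$ be the valuation of type $\theta_j$. Call $\eta_{-j}$ \emph{admissible} if
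\begin{enumerate}[label=(\alph*)]
\item $\eta_i^{[d_i]}=\theta_i^{[d_i]}$ for every $i\ne j$, and
\item every $(x,t)$ in the menu at $\eta_{-j}$ with $U_j(x)\ge H^{\ell+2}$ satisfies $U_j(x)-t\le H^\ell/\delta$.
\end{enumerate}
The \emph{list} $P_{j,\ell}(d)$ consists of the plans $a$ for which the menu at some admissible $\eta_{-j}$ contains a pair $(x,t)$ with $S_j(a)\subseteq x$ and $t\le H^\ell$. By construction,
\begin{equation}\label{eq:measurable}
P_{j,\ell}(d)\text{ depends on $\theta$ only through }\bigl(\theta_i^{[d_i]}\bigr)_{i\ne j}\text{ and }\theta_j^{[\ell+2]} .
\end{equation}

The next lemma is the only place where incentives are used.

\begin{lemma}\label{lem:list}
Let $\ell<h$. Suppose that, on the profile $\theta$, the procedure opens $(j,\ell)$ when the other bidders' depths are $d$.
\begin{enumerate}[label=(\roman*)]
\item Every $a\in P_{j,\ell}(d)$ has $\theta_j(a)\le\ell$.
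\item If bidder $j$ wins a package that is worth $H^\ell$ and contains $S_j(a)$, then $a\in P_{j,\ell}(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $a\in P_{j,\ell}(d)$ and $\theta_j(a)\ge\ell+1$. Let $\eta_{-j}$ be an admissible profile that puts $a$ on the list, and let $u$ be bidder $j$'s truthful payoff at $(\theta_j,\eta_{-j})$. Some report wins her a package worth at least $H^{\ell+1}$ for at most $H^\ell$. By \eqref{eq:regret} and $1-\beta=\alpha+\delta$,
\begin{equation}\label{eq:lower}
u\ge(\alpha+\delta)(H-1)H^\ell>0 .
\end{equation}
In particular, she wins some package $x$ when she bids truthfully. By (a) and Lemma~\ref{lem:simulation}(ii), the procedure also opens $(j,\ell)$ on $(\theta_j,\eta_{-j})$. Her final surplus at that profile therefore satisfies $V_j\le H^\ell$.

If $U_j(x)\ge H^{\ell+2}$, then (b) and \eqref{eq:H} give $u\le H^\ell/\delta<\delta(H-1)H^\ell$. Otherwise $U_j(x)\le H^{\ell+1}$, and \eqref{eq:discount} and \eqref{eq:H} give
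\[
u\le\alpha U_j(x)+(1-\alpha)V_j\le H^\ell+\alpha(H-1)H^\ell<(\alpha+\delta)(H-1)H^\ell .
\]
Both cases contradict \eqref{eq:lower}.

(ii) Payments are non-negative, so bidder $j$'s truthful payoff at $\theta$ is at most $H^\ell$. By \eqref{eq:regret}, no entry of the menu at $\theta_{-j}$ gives her more than $H^\ell/(1-\beta)\le H^\ell/\delta$. Thus $\theta_{-j}$ is admissible. By \eqref{eq:discount} she pays at most $H^\ell$, so her truthful outcome puts $a$ on the list.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
A given plan has level $0$ for all $s$ bidders with probability $s^{-2s}$, independently across the $s^{2s}$ plans. Such a plan therefore exists with probability at least $1-1/e$. By Lemma~\ref{lem:plans}(i), $\E[W^\star]\ge s/2$.

To bound the auction's welfare, put $k=3C$ and $N_\ell=s^2/q_{\ell+1}=s^2q_\ell^{-C}$ for $\ell<h$. We use $s\ge3$, $sq_\ell\le q_\ell^{1/2}$, and $\sum_\ell q_\ell\le(h+1)s^{-2}\le1/2$. We first show that three events are unlikely.

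\medskip
\noindent\textbf{Event 1: a long list avoids the next level.} Let $E_1$ be the event that, for some $j$, some $\ell<h$, and some depth vector $d$, the list $P_{j,\ell}(d)$ has at least $N_\ell$ plans and all of them satisfy $\theta_j(a)\le\ell$.

Fix $(j,\ell,d)$, and condition on $\theta_{-j}$ and $\theta_j^{[\ell+2]}$. By \eqref{eq:measurable}, this fixes the list. The levels $\theta_j(a)$ remain independent across plans. Each is either known to be at least $\ell+2$ or equals $\ell+1$ with conditional probability at least $q_{\ell+1}$. If the list has at least $N_\ell$ plans, the probability that all have level at most $\ell$ is therefore at most
\[
(1-q_{\ell+1})^{N_\ell}\le e^{-s^2}.
\]
There are $sh(h+2)^{s-1}\le s^{s+1}$ triples $(j,\ell,d)$. Hence $\Pr[E_1]\le s^{s+1}e^{-s^2}\le s^{-2}$.

\medskip
\noindent\textbf{Event 2: a short list contains a popular plan.} Let $E_2$ be the event that the following holds for some $j$ and some $\ell<h$. The procedure reaches a stage, with depths $(d_i)$, at which it is about to open $(j,\ell)$. The list $P_{j,\ell}(d)$ at that stage has fewer than $N_\ell$ plans. Some plan on it has level exactly $\ell$ for at least $k$ bidders $i$ with $d_i>\ell$.

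Fix $(j,\ell)$, and condition on any history after which $(j,\ell)$ is about to be opened. Distinct such histories are disjoint events. By Lemma~\ref{lem:simulation}(ii), conditioning on the history is the same as conditioning on the functions $\theta_i^{[d_i]}$ for the corresponding fixed depths. Since $d_j=\ell+1$, this fixes the list by \eqref{eq:measurable}. The undisclosed levels remain independent, with each $\theta_i(a)$ conditioned only on being below $d_i$. Level $-1$ has prior probability at least $1/2$. So, if $d_i>\ell$, the conditional probability that $\theta_i(a)=\ell$ is at most $2q_\ell$.

The probability that $(j,\ell)$ triggers $E_2$ is thus at most
\[
N_\ell\binom sk(2q_\ell)^k\le s^2q_\ell^{-C}\,(sq_\ell)^k\le s^2q_\ell^{k/2-C}=s^2q_\ell^{C/2}\le s^{2-C}\le s^{-4},
\]
where the first inequality uses $2^k\le k!$. There are fewer than $s^2$ pairs $(j,\ell)$, so $\Pr[E_2]\le s^{-2}$.

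\medskip
\noindent\textbf{Event 3: a plan is popular at the top level.} Let $E_3$ be the event that some plan has level $h$ for at least $k$ bidders. By \eqref{eq:parameters},
\[
\Pr[E_3]\le s^{2s}(sq_h)^k\le s^{2s}q_h^{k/2}=s^{2s-3C^{h+1}}\le s^{-s}\le s^{-2}.
\]

\medskip
\noindent\textbf{Welfare.} Suppose that none of the three events occurs. Call a bidder \emph{served} if she wins a package of positive value. For each served bidder $i$, choose a plan $a_i$ with $S_i(a_i)\subseteq x_i$ and $U_i(x_i)=H^{\theta_i(a_i)}$. If at most $c$ bidders are served, then $W\le cH^h$. Otherwise, feasibility and Lemma~\ref{lem:plans}(ii) imply that all the $a_i$ equal one plan $a$.

Let $I_\ell$ be the set of served bidders with $\theta_i(a)=\ell$. We claim that $|I_\ell|<k$ for every $\ell$. For $\ell=h$ this holds because $E_3$ does not occur. Let $\ell<h$ and $I_\ell\ne\varnothing$. Each $i\in I_\ell$ wins a package worth $H^\ell$, so her final surplus is at most $H^\ell$. By Lemma~\ref{lem:simulation}(i), $(i,\ell)$ is opened at some stage.

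Let $j$ be the first member of $I_\ell$ for whom this happens, and consider the depths just before that opening. Every $i\in I_\ell$ has $d_i>\ell$. By Lemma~\ref{lem:list}(i) and the absence of $E_1$, the list $P_{j,\ell}(d)$ has fewer than $N_\ell$ plans. By Lemma~\ref{lem:list}(ii), it contains $a$. Since $E_2$ does not occur, $|I_\ell|<k$, as claimed. It follows that
\[
W\le3C\sum_{\ell=0}^hH^\ell\le5CH^h .
\]

The three events together have probability at most $3s^{-2}\le1/s$, and welfare never exceeds $sH^h$. Therefore $\E[W]\le(5C+c)H^h+H^h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:posted}]
We use two routines. The first is an English auction for $M$. All other non-empty packages have infinite prices. The bidders' prices for $M$ start at zero and rise by $1/2$ in rotation. A bidder exits when she no longer demands $M$, and the last remaining bidder wins at her current price. When bidder $j$ exits, every remaining bidder has accepted a price of at least $U_j(M)$. Welfare is therefore $u^\star=\max_iU_i(M)$. Truthful bidding is optimal, since a bidder who exits earns zero and her price can only rise.

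The second routine \emph{elicits} a valuation. Starting from zero prices, raise the price of every demanded package by one, and repeat until $\varnothing$ is demanded. Each step lowers $V_i$ by one and preserves the identity $p_i(x)=\max\{U_i(x)-V_i,0\}$. At the end $V_i=0$ and $p_i=U_i$.

Let $r=m^{1/(c+1)}$. With probability $1/2$, run the English auction. Otherwise proceed as follows.
\begin{enumerate}
\item Put each bidder in a sample $T$ independently with probability $1/2$. Elicit the valuations in $T$, and let $X$ be the largest welfare that these bidders could achieve by themselves. They win nothing.
\item Give each good the price $p^0=X/(16cm)$. Approach the other bidders in a fixed order. Quote to bidder $i$ the current linear prices, with an infinite price for any good that has sold out. She names a demanded package $y_i$.
\item With probability $1/(Lr)$, independently of everything else, she wins $y_i$ at the quoted price. Otherwise she wins nothing. In either case, the prices of the goods in $y_i$ are doubled for later bidders.
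\end{enumerate}
A bidder's prices stay at zero until her turn and are not changed after it. For each realization of the coins this is a pay-as-bid ascending auction. A bidder either wins nothing whatever she does, or chooses a package at prices that she cannot influence. Truthful bidding is thus an ex-post equilibrium.

If $u^\star\ge W^\star/(16cr)$, the English auction alone contributes at least $W^\star/(32cr)$ to expected welfare, which suffices. So assume that $u^\star<W^\star/(16cr)$, and let $(x_i^\star)$ be efficient. The sum $\sum_{i\in T}U_i(x_i^\star)$ has mean $W^\star/2$ and variance at most $u^\star W^\star/4$. By Chebyshev's inequality, it is within $W^\star/4$ of its mean with probability at least $1/2$. Condition on such a sample. Then
\[
W^\star/4\le X\le W^\star\qquad\text{and}\qquad\sum_{i\notin T}U_i(x_i^\star)\ge W^\star/4 .
\]

No bidder names a good whose price exceeds $u^\star$, and $u^\star\le4X=64cm\,p^0$. Each good is therefore named at most $L$ times. It sells out only if $c$ of the associated coins succeed, which has probability at most $L^c(Lr)^{-c}=r^{-c}$. So at most $mr^{-c}=r$ goods sell out in expectation.

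Call bidder $i\notin T$ \emph{blocked} if some good in $x_i^\star$ eventually sells out, and let $Y$ be the sum of $U_i(x_i^\star)$ over blocked bidders. Each good blocks at most $c$ bidders, so $\E[Y]\le cru^\star\le W^\star/16$.

Let $Z=\sum_{i\notin T}U_i(y_i)$, and let $\bar p_g$ be the price of good $g$ after all doublings, ignoring whether it has sold out. Bidder $i$'s turn raises the sum of the prices by the price of $y_i$, which is at most $U_i(y_i)$. Hence $\sum_g\bar p_g\le mp^0+Z$. An unblocked bidder could have named $x_i^\star$, so
\[
U_i(y_i)\ge U_i(x_i^\star)-\sum_{g\in x_i^\star}\bar p_g .
\]
Summing over the unblocked bidders gives $Z\ge W^\star/4-Y-c(mp^0+Z)$. Since $cmp^0\le W^\star/16$, we obtain $(c+1)\E[Z]\ge W^\star/8$.

Conditional on the sample, expected welfare equals $\E[Z]/(Lr)$. The posted-price branch is chosen and the sample is of the required kind with probability at least $1/4$. This gives the stated guarantee.
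\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove (i) for all $(\alpha,\beta)$-auctions with $\delta=1-\alpha-\beta>0$, allowing $D$ to depend on $c$ and $\delta$. The theorem is the case $\delta=1$. By enlarging $D$, we may assume that $\kappa$ is large. Set
\[
s=\bigl\lfloor\kappa e^{-D_0\sqrt{\log\kappa}}\bigr\rfloor,\qquad h=\bigl\lceil\sqrt{\log s}\,\bigr\rceil,\qquad C=\bigl\lceil e^{\sqrt{\log s}}\bigr\rceil,\qquad H=\lfloor\delta^{-2}\rfloor+2 .
\]
For large $\kappa$, Lemma~\ref{lem:plans} applies to $s$, and $C\ge6$ and \eqref{eq:parameters} hold. Moreover, $s\le n$ and $s^{c+1}e^{D_0\sqrt{\log s}}\le\kappa^{c+1}\le m$.

Use the distribution \eqref{eq:prior}, with any remaining goods worthless and any remaining bidders having the zero valuation. These goods and bidders do not affect the proof of Proposition~\ref{prop:hard}, since the bids of a zero bidder are known in advance. That proposition gives
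\[
\frac{\E[W]}{\E[W^\star]}\le\frac{2(5C+c+1)H^h}{s}\le\frac{e^{D\sqrt{\log\kappa}}}{\kappa}
\]
for a suitable $D$. Averaging extends this inequality to lotteries. A lottery with guarantee $\rho$ satisfies $\E[W]\ge\rho\,\E[W^\star]$, so $\rho$ obeys the same bound.

For (ii), if $\kappa=n$, use the English auction for $M$, whose welfare is $\max_iU_i(M)\ge W^\star/n$. Otherwise $m=\kappa^{c+1}$. Then $L$ is at most $\log\kappa$ times a constant depending on $c$, and Proposition~\ref{prop:posted} applies.
\end{proof}

\subsection{Proofs of Section~\ref{sec:discounts}}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
(i) The impossibility was established for $(\alpha,\beta)$-auctions in the proof of Theorem~\ref{thm:main}. The auctions in part (ii) of that theorem are $(\alpha,\beta)$-auctions for all $\alpha$ and $\beta$, because they are pay-as-bid and truthful payoffs are non-negative and maximal.

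(ii) Elicit every valuation as in the proof of Proposition~\ref{prop:posted}. The final surpluses are zero, so $B_i=U_i$. Choose an efficient allocation $(x_i)$. Let $W^\star_{-i}$ be the largest welfare attainable without bidder $i$, and charge her
\[
t_i=\max\bigl\{t_i^{\mathrm{VCG}},\ (1-\alpha)U_i(x_i)\bigr\},\qquad\text{where }t_i^{\mathrm{VCG}}=W^\star_{-i}-\sum_{j\ne i}U_j(x_j).
\]
Since $0\le t_i^{\mathrm{VCG}}\le U_i(x_i)$, condition \eqref{eq:discount} holds and a bidder who wins nothing pays nothing.

Let $\pi_i=W^\star-W^\star_{-i}=U_i(x_i)-t_i^{\mathrm{VCG}}$, so that $0\le\pi_i\le U_i(x_i)$. Truthful bidding earns
\[
\min\{\pi_i,\ \alpha U_i(x_i)\}\ge\alpha\pi_i\ge(1-\beta)\pi_i .
\]
If a misreport leads to the allocation $(x_j')$, bidder $i$ pays at least $W^\star_{-i}-\sum_{j\ne i}U_j(x_j')$. She then earns at most $\sum_jU_j(x_j')-W^\star_{-i}\le\pi_i$. Hence \eqref{eq:regret} holds.
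\end{proof}

\singlespacing
\end{document}
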